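# Genus one mirror symmetry for all Calabi–Yau complete intersections in projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the BCOV conjecture at genus one for every smooth Calabi–Yau complete intersection of dimension at least three in projective space. In this class it was known for hypersurfaces and for the intersection of two cubics in $\mathbb P^5$. We also compute the BCOV invariant of mirrors of weighted complete intersections, including all thirteen smooth hypergeometric threefolds. The main step shows that the topological zeta function of a Batyrev–Borisov mirror degeneration is given by the total Chern class of the original variety. This proves, for toric complete intersections, the predicted equality between the growth rate of the BCOV invariant and $\frac{(-1)^{n+1}}{12}\int c_{n-1}H$.

## 1. Introduction

A Calabi–Yau manifold is a connected projective manifold with trivial canonical bundle. We write $\tau$ for its BCOV invariant [FLY, EFM1]. The conjecture of [BCOV], in the form given in [EFM2], says that $\tau$ on the mirror family of an $n$-fold $X$ computes the genus one Gromov–Witten potential

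$$F_1^A(Q)=-\frac1{24}\Big(\int_Xc_{n-1}(X)H\Big)\log Q+\sum_{d>0}N_1^d(X)Q^d .$$

### 1.1. Previous results

The conjecture was proved in the following cases:

- the quintic threefold, by Fang–Lu–Yoshikawa [FLY];
- projective hypersurfaces, by Eriksson–Freixas i Montplet–Mourougane [EFM2];
- the threefold $X_{3,3}\subset\mathbb P^5$, by Eriksson–Pochekai [EP], with computer assistance.

These proofs use the computations of $F_1^A$ by Zinger [Zi] and Popa [Po]. Abánades-Joglar and Eriksson [AE] treat surfaces and prove compatibility with products.

In a degeneration, $\log\tau(Y_t)=\kappa\log|t|^2+o(\log|t|)$. Formulas for $\kappa$ in terms of a model of the degeneration are given in [EFM1, EF]. Mirror symmetry predicts that $\kappa=\frac{(-1)^{n+1}}{12}\int_Xc_{n-1}(X)H$ at a large complex structure limit. The introduction of [EFM1] describes this as seemingly out of reach, even for Batyrev's mirrors.

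### 1.2. New results

Let $\mathbb P(w_1,\dots,w_N)$ be a well-formed weighted projective space and $H=\mathcal O(1)$. Fix a partition $\{1,\dots,N\}=B_1\sqcup\dots\sqcup B_l$ with $|B_i|\ge2$, and put

$$d_i=\sum_{j\in B_i}w_j,\qquad n=N-l-1,\qquad A=\prod_i d_i^{d_i}\Big/\prod_j w_j^{w_j}.$$

Assume $n\ge3$. Let $X$ be a smooth complete intersection of degrees $d_1,\dots,d_l$ that avoids the singular locus of the ambient space. Taking all $w_j=1$ gives all Calabi–Yau complete intersections of dimension at least three in projective space. The affine mirror family [BvS, BB] is

$$Y_z^\circ=\Big\{x\in(\mathbb C^*)^N:\ \sum_{j\in B_i}x_j=1\ \ (1\le i\le l),\quad \prod_jx_j^{w_j}=z\Big\}.$$

A *Calabi–Yau model* is a smooth projective family $(Y_z)$ of Calabi–Yau manifolds, over a nonempty Zariski open set $U\subset\mathbb C\setminus\{0,1/A\}$, whose generic fibre is birational over $\mathbb C(z)$ to that of $(Y_z^\circ)$.

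Put $\theta=z\,d/dz$ and

$$\sum_{q\ge0}\phi_q(z)\epsilon^q=\sum_{k\ge0}z^{k+\epsilon}\,\frac{\prod_i\prod_{r=1}^{d_ik}(d_i\epsilon+r)}{\prod_j\prod_{r=1}^{w_jk}(w_j\epsilon+r)}.\tag{1}$$

Define $I_{0,q}=\phi_q$, $I_{p,q}=\theta(I_{p-1,q}/I_{p-1,p-1})$ and $I_p=I_{p,p}\in1+z\mathbb C\{z\}$. The mirror map is $Q(z)=\exp(\phi_1/\phi_0)$. All norms below are $L^2$ norms.

**Theorem A.** *Let $X\subset\mathbb P^{N-1}$ be any smooth Calabi–Yau complete intersection of dimension $n\ge3$.*

1. *There is a Calabi–Yau model over $\mathbb C\setminus\{0,1/A\}$ with $h^{n-1,1}=1$. It is strongly unipotent at $0$: all local monodromies are unipotent and all limit mixed Hodge structures are Hodge–Tate.*
2. *Its cohomology is the sum of a constant variation and a variation $\mathbb V\subset H^n$ with Hodge numbers $(1,\dots,1)$ and maximally unipotent monodromy at $0$.*
3. *The BCOV conjecture at genus one holds. That is, if $\tilde\eta_p$ is the distinguished section of $\mathbb V^{n-p,p}$ (see §5), then near $z=0$*

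$$\tau(Y_z)=C\,\big|\exp((-1)^nF)\big|^4\,\|\tilde\eta_0\|^{\chi(Y_z)/6}\prod_{p=0}^n\|\tilde\eta_p\|^{2(-1)^{n+1}(n-p)},\tag{2}$$

*where $F=F_1^A(Q(z))$ and $C>0$ is constant.*

The main theorem of [EP] is the case $(d_1,d_2)=(3,3)$.

**Theorem B.** *For arbitrary weights, the cohomology of any Calabi–Yau model is the sum of a variation with finite monodromy and a variation $\mathbb V$ as above. Formula (2) holds with $F$ equal to*

$$F_1^B=-\frac{\int_Xc_{n-1}H}{24}\log z+\frac{\chi(X)}{24}\log I_0-\frac{n+1}{48}\log(1-Az)-\sum_{0\le p\le n/2}\frac{(n+1-2p)^2}{8}\log I_p .\tag{3}$$

*Calabi–Yau models exist for all thirteen smooth hypergeometric threefolds*

$$X_5,\ X_{2,4},\ X_{3,3},\ X_{2,2,3},\ X_{2,2,2,2},\ X_6,\ X_8,\ X_{10},\ X_{4,4},\ X_{6,6},\ X_{3,4},\ X_{2,6},\ X_{4,6}.$$

For $X_6$, $X_8$ and $X_{10}$, the genus one formula in Lei's preprint [Le] states that $F_1^A(Q(z))$ is the series (3). So (2) holds with $F=F_1^A$ for these too. Nothing else in this paper depends on [Le].

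**Theorem C.** *Let $P$ be a projective simplicial toric variety of dimension $n+l$, with primitive ray generators $b_1,\dots,b_N\in\mathbb Z^{n+l}$ and toric divisors $D_j$. Let $\{1,\dots,N\}=B_1\sqcup\dots\sqcup B_l$, with each $L_i=\sum_{j\in B_i}D_j$ nef. Let $X\ne\emptyset$ be a transverse intersection of divisors of classes $L_1,\dots,L_l$, contained in the smooth locus of $P$. Let $H=\sum h_jD_j$ be ample, with $h_j\in\mathbb Z$.*

*If $(Y_t)$ is a projective family of Calabi–Yau manifolds whose generic fibre is birational over $\mathbb C(t)$ to*

$$\Big\{u\in(\mathbb C^*)^{n+l}:\ \sum_{j\in B_i}t^{h_j}u^{b_j}=1\ \ (1\le i\le l)\Big\},\tag{4}$$

*then $\chi(Y_t)=(-1)^n\chi(X)$, and at $t=0$*

$$\kappa=\frac{(-1)^{n+1}}{12}\int_Xc_{n-1}(X)H .$$

Theorem C puts no restriction on the Picard number. It applies to all Batyrev–Borisov mirror pairs of threefolds (§7.2).

As in [FLY, EFM2, EP], the constant $C$ is not determined. For general weights in dimension greater than three, we do not assert that smooth models exist.

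**Method.** As in those papers, we reduce the problem to the singularities of a harmonic function on a punctured sphere. They determine this function at $z=1/A$ and $z=\infty$, and the fibre at $\infty$ is the source of the difficulties in [EP]. We instead compute directly at the large complex structure limit $z=0$. Motivic integration was used for BCOV invariants, in a different way, by Fu–Zhang [FZ].

## 2. The BCOV invariant and the topological zeta function

For a simple normal crossing (snc) divisor $\sum E_i$, put $E_J=\bigcap_{j\in J}E_j$ and $E_J^\circ=E_J\setminus\bigcup_{i\notin J}E_i$. We use three known results.

**(F1)** [EFM2, Theorem 2.3]. Consider a polarized family of Calabi–Yau $n$-folds of Euler characteristic $\chi$ over a smooth algebraic curve. If $\eta$ and $\eta_{p,q}$ are local holomorphic frames of $H^{n,0}$ and $\det H^{p,q}$, then the following function is harmonic:

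$$\log\tau-\frac{\chi}{12}\log\|\eta\|^2+\sum_{p,q}(-1)^{p+q}p\log\|\eta_{p,q}\|^2 .$$

**(F2)** [EFM1, Theorem 6.5]. At a puncture of such a curve, $\log\tau(Y_t)=\kappa\log|t|^2+o(\log|t|)$ for some $\kappa\in\mathbb Q$. Suppose that $\mathcal X$ is a projective semistable model, with $\mathcal X_0=\sum E_i$. Let $K$ be the divisor on $\mathcal X$ of a local generator of the direct image of $K_{\mathcal X}$. Then

$$\begin{aligned}\kappa={}&\frac{3n+1}{12}\big(\chi(Y_t)-\chi(\mathcal X_0)\big)+\sum_{J\ne\emptyset}(-1)^{|J|}\frac{(|J|-1)(3|J|+6n+2)}{24}\chi(E_J)\\&-\frac{(-1)^n}{12}\int_Kc_n(\Omega^1_{\mathcal X})-\frac{(-1)^n}{12}\sum_{J\neq\emptyset}\int_{E_J}c_1(\Omega^1_{E_J})\,c_{n-|J|}(\Omega^1_{E_J}).\end{aligned}\tag{5}$$

The monodromy terms of the general formula vanish in the semistable case.

**(F3)** Change of variables in motivic integration (Kontsevich; see [DL2, Ba2]). Consider a smooth variety in characteristic zero, a closed subset $G$, and a regular top-degree form with snc divisor $\sum(a_i-1)E_i$. The class

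$$\sum_J[E_J^\circ\cap G]\prod_{j\in J}\frac{\mathbb L-1}{\mathbb L^{a_j}-1}$$

in the completed Grothendieck ring is unchanged by pullback along a proper birational morphism from another such variety. Over $\mathbb C$, so is its specialization $\sum_J\chi(E_J^\circ\cap G)\prod_{j\in J}a_j^{-1}$.

### 2.1. The zeta function

Let $V$ be a geometrically irreducible $n$-fold over $\mathbb C(t)$. Let $\omega\ne0$ be an $n$-form that is regular on smooth proper models of $V$, and put $\Omega=\frac{dt}t\wedge\omega$.

An *snc model* is a smooth variety $\mathcal X$, proper over a small Zariski neighbourhood of $t=0$ and with generic fibre birational to $V$, together with an snc divisor $\sum E_i$ such that

$$\mathcal X_0=\sum m_iE_i,\qquad\operatorname{div}\Omega=\sum(\nu_i-1)E_i .$$

Horizontal components have $m_i=0$ and $\nu_i\ge1$. Following Denef–Loeser [DL1], put

$$Z(s)=\sum_J\chi(E_J^\circ\cap\mathcal X_0)\prod_{j\in J}\frac1{\nu_j+sm_j}.$$

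Applying (F3) to $t^s\Omega$ for large integers $s$ shows that $Z$ does not depend on the snc model.

Call $\omega$ *normalized* if $\min\{\nu_i:m_i>0\}=0$. Equivalently, $|t|^{2s}|\Omega\wedge\overline\Omega|$ is integrable near $t=0$ exactly when $s>0$. So this condition is independent of the model and is preserved by base change.

**Proposition 1.** *If $\omega$ is normalized and $V$ is birational to the generic fibre of a projective semistable degeneration $(Y_t)$ of Calabi–Yau manifolds, then*

$$Z(s)=\chi(Y_t)\,s^{-1}+12\kappa\,s^{-2}+O(s^{-3})\qquad(s\to\infty).$$

*Proof.* Compute on the semistable model, where $K=\sum\nu_iE_i$. Put $e_k=\sum_{|J|=k}\chi(E_J^\circ)$, so that $\chi(Y_t)=e_1$. Since $\chi(E_J)=\sum_{J'\supset J}\chi(E_{J'}^\circ)$, we have

$$\sum_{J\ne\emptyset}(-1)^{|J|}|J|(|J|-1)\chi(E_J)=2e_2,\qquad\sum_{J\ne\emptyset}(-1)^{|J|}(|J|-1)\chi(E_J)=\chi(\mathcal X_0)-e_1 .$$

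Hence the first line of (5) equals $e_2/4$.

Let $c=c(T_{\mathcal X}(-\log\mathcal X_0))$. Then $c(T_{E_J})$ is the restriction of $c\prod_{i\notin J}(1+E_i)$, and $\chi(E_J^\circ)=\int_{E_J}c$ for $J\ne\emptyset$. By adjunction, the second line of (5) is the following sum, which includes $J=\emptyset$:

$$-\frac1{12}\sum_J\int c\,\Big(K+\sum_{j\in J}E_j\Big)\prod_{j\in J}(-E_j)\prod_{i\notin J}(1+E_i)=-\frac1{12}\int c\,\Big(K-\sum_iE_i^2\Big).$$

As $\sum E_i$ is principal, $\sum E_i^2=-2\sum_{i<j}E_iE_j$. Adding the two lines gives

$$12\kappa=e_2-\sum_i\nu_i\,\chi(E_i^\circ).$$

This is the coefficient of $s^{-2}$ in $Z(s)$, and the coefficient of $s^{-1}$ is $e_1$. ∎

Any projective family has a projective semistable model after a base change $t=t'^e$ [KKMS]. This base change multiplies $\kappa$ by $e$.

**Corollary 2.** *Let $\mathcal X$ be a smooth variety, proper over a neighbourhood of $0$, with generic fibre birational to that of a projective family $(Y_t)$ of Calabi–Yau manifolds. Suppose that $\operatorname{div}(dt\wedge\omega)$ is supported on an snc divisor whose strata are all smooth over the base.*

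*If $\mathcal X_0$ is smooth, then $\kappa=0$. If $t$ has exactly one critical point on $\mathcal X_0$, and it is nondegenerate, then*

$$\kappa=\frac{n+1}{24}\quad(n\text{ odd}),\qquad\kappa=-\frac{n-2}{24}\quad(n\text{ even}).$$

*Proof.* Choose a base change $t=t'^{2k}$ after which $(Y_t)$ has a semistable model. If $\mathcal X_0$ is smooth, the pullback of $\mathcal X$ shows that $\omega$ is normalized and that $Z(s)$ is a constant multiple of $1/s$.

In the second case, the pullback has one singular point $\sum_{i=0}^n x_i^2=t'^{2k}$, away from the horizontal divisor. It is resolved by $k$ point blow-ups. The new central fibre is a reduced chain $E_0,\dots,E_k$ with $\nu_j=j(n-1)$, so $\omega$ is normalized.

Each $E_{j-1}\cap E_j$ is a smooth quadric $\mathcal Q$ of dimension $n-1$. For $0<j<k$, the stratum $E_j^\circ$ is a $\mathbb C^*$-bundle over $\mathcal Q$, and $E_k^\circ$ is homotopy equivalent to $S^n$. Therefore

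$$Z(s)=\frac{\mathrm{const}}s+\sum_{j=1}^k\frac{\chi(\mathcal Q)}{(s+\nu_{j-1})(s+\nu_j)}+\frac{1+(-1)^n}{s+k(n-1)}.$$

Proposition 1 gives $24\kappa=\chi(\mathcal Q)-(n-1)(1+(-1)^n)$. Finally, $\chi(\mathcal Q)$ is $n+1$ for odd $n$ and $n$ for even $n$. ∎

When $\mathcal X$ itself has Calabi–Yau fibres, this is the formula of [EFM1] for an ordinary double point.

## 3. Proof of Theorem C

Put $f_i=\sum_{j\in B_i}t^{h_j}u^{b_j}-1$. On the variety (4), consider

$$\omega=\operatorname{Res}\frac{d\log u_1\wedge\dots\wedge d\log u_{n+l}}{f_1\cdots f_l}.$$

**Proposition 3.** *The form $\omega$ is regular on smooth proper models of the generic fibre and is normalized. Moreover,*

$$Z(s)=\int_X\frac{c(\Omega^1_X)}{s-H}=\sum_{k=0}^n\frac{(-1)^{n-k}}{s^{k+1}}\int_Xc_{n-k}(X)H^k .$$

A base change of order $e$ replaces $H$ by $eH$ and $\kappa$ by $e\kappa$. So Propositions 1 and 3 imply Theorem C.

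The proof uses toric compactification as in [Kh]. The passage from polyhedral integrals to characteristic classes is in the spirit of [AGIS].

*Proof.* **Step 1: cones.** Add an index $0_i$ to each block, and put $\hat B_i=B_i\cup\{0_i\}$ and $\hat B=\bigsqcup\hat B_i$. Set $x_j=t^{h_j}u^{b_j}$ for $1\le j\le N$. Set $x_{0_i}=-1$, $b_{0_i}=0$ and $h_{0_i}=0$. Thus $f_i=\sum_{j\in\hat B_i}x_j$.

On the lattice $\Lambda=\mathbb Z^{n+l}\times\mathbb Z\times\mathbb Z^l$, with coordinates $(y,\lambda,\beta)$, define linear forms

$$\alpha_j=\langle y,b_j\rangle+\lambda h_j+\beta_i\qquad(j\in\hat B_i).$$

In particular $\alpha_{0_i}=\beta_i$. For $S\subset\hat B$, put $S_i=S\cap\hat B_i$ and $S'=S\cap\{1,\dots,N\}$. Call $S$ *admissible* if every $S_i$ is nonempty and the $b_j$ with $j\in S'$ are the ray generators of a cone of the fan of $P$.

For admissible $S$, the forms $\alpha_j$ with $j\in S$ are linearly independent, because $P$ is simplicial. Define

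$$\mu_S=\big|\operatorname{coker}\big((\alpha_j)_{j\in S}:\Lambda\to\mathbb Z^S\big)\big|,$$

$$C_S=\{\lambda\ge0,\ \ \alpha_j\ge0\text{ for all }j,\ \ \alpha_j=0\text{ for }j\in S\}\subset\Lambda_{\mathbb R}.$$

Fix $\lambda>0$ and $\beta\ge0$. The inequalities $\alpha_j\ge0$ then define the polytope of the ample divisor $\lambda H+\sum\beta_iL_i$. This is a simple polytope whose normal fan is the fan of $P$. It follows that $C_S$ has dimension $n+2l+1-|S|$, and that at its general point $\lambda>0$ and $\alpha_j>0$ for all $j\notin S$.

For $v=(y,\lambda)$ with $\lambda\ge0$, there is a unique $\beta(v)\ge0$ such that $\min_{j\in\hat B_i}\alpha_j=0$ for every $i$. Let $S(v)$ be the set of $j$ with $\alpha_j(v,\beta(v))=0$. By the previous paragraph, $S(v)$ is admissible when $\lambda>0$. Forgetting $\beta$ identifies $C_S$ with $\{v:S(v)\supset S\}$, and this identification respects lattices.

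**Step 2: an snc model.** Choose a smooth fan $\Pi$ with support $\{\lambda\ge0\}\subset\mathbb R^{n+l+1}$ on whose cones $\beta(v)$ is linear. Its toric variety is proper over the $t$-line. The set $S(v)$ is constant on the relative interior of each cone $\sigma$. Call it $S=S(\sigma)$, and choose $j_i\in S_i$.

The functions $\tilde f_i=f_i/x_{j_i}$ are regular on the affine chart of $\sigma$. On the orbit $O_\sigma$ they restrict to $\sum_{j\in S_i}x_j/x_{j_i}$. Their common zeros in the various charts glue to a closed subscheme $\mathcal X$.

Suppose that $O_\sigma$ lies over $t=0$. Then $S$ is admissible. So the monomials $x_j/x_{j_i}$, for $j\in S_i\setminus\{j_i\}$, are independent characters of $O_\sigma$ up to sign. They define a smooth surjection $O_\sigma\to(\mathbb C^*)^{|S|-l}$, and $\mathcal X\cap O_\sigma$ is the preimage of

$$\prod_i\Big\{\sum_{j\in S_i}x_j=0\Big\}\subset\prod_i(\mathbb C^*)^{S_i}/\mathbb C^* .$$

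This product is empty or smooth of codimension $l$. Its Euler characteristic is $\varepsilon_S=\prod_i\varepsilon(|S_i|)$, where

$$\varepsilon(0)=\varepsilon(1)=0,\qquad\varepsilon(k)=(-1)^k\quad(k\ge2).$$

By properness, over a neighbourhood of $t=0$ the scheme $\mathcal X$ is smooth and the toric boundary cuts out an snc divisor on it.

If $\dim\sigma<\dim C_S$, the fibres of the surjection are unions of positive-dimensional tori, so $\chi(\mathcal X\cap O_\sigma)=0$. If $\dim\sigma=\dim C_S$, the surjection is finite of degree $\mu_S$, so $\chi(\mathcal X\cap O_\sigma)=\mu_S\varepsilon_S$.

Locally, $\Omega$ is $\prod_ix_{j_i}^{-1}$ times a generator of the log canonical bundle. Hence the divisor of a ray with primitive generator $v$ has

$$m=\lambda(v),\qquad\nu=|\beta(v)|:=\sum_i\beta_i(v)\ge0 .$$

If $\lambda(v)=0$ and $\beta(v)=0$, then $\langle y,b_j\rangle\ge0$ for all $j$, which forces $v=0$. So horizontal divisors have $\nu\ge1$, and $\omega$ is regular on the generic fibre of $\mathcal X$.

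**Step 3: integration.** For $s>0$, the product of the factors $1/(\nu+sm)$ over the rays of $\sigma$ is $\int_\sigma e^{-|\beta|-s\lambda}$, taken with lattice measure. The cones with $S(\sigma)=S$ and $\dim\sigma=\dim C_S$ subdivide $C_S$. Therefore

$$Z(s)=\sum_{S\text{ admissible}}\mu_S\,\varepsilon_S\int_{C_S}e^{-|\beta|-s\lambda}.$$

The lattice measure on the span of $C_S$ is $\mu_S\prod_{j\in S}\delta(\alpha_j)\,dy\,d\lambda\,d\beta$.

For ample $\sum c_jD_j$, the polytope $\{y:\langle y,b_j\rangle+c_j\ge0\}$ has volume $\int_P\exp(\sum c_jD_j)$. Differentiate this identity in the $c_j$ with $j\in S'$. For fixed $(\lambda,\beta)$, we find that the integral of $\prod_{j\in S'}\delta(\alpha_j)\,dy$ over the corresponding face is

$$\int_Pe^{\lambda H+\sum\beta_iL_i}\prod_{j\in S'}D_j .$$

Put $D_{0_i}=1-L_i\in H^*(P,\mathbb Q)$ and $D^S=\prod_{j\in S}D_j$. Integrating over $\lambda$ and over the $\beta_i$ with $0_i\notin S$ gives

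$$Z(s)=\int_P\frac{\Sigma}{(s-H)\prod_i(1-L_i)},\qquad\Sigma=\sum_{S\text{ admissible}}\mu_S^2\,\varepsilon_S\,D^S .\tag{6}$$

**Step 4: evaluation of $\Sigma$.** Let $\Gamma$ be the group of $g\in(\mathbb C^*)^{\hat B}$ such that $\prod_jg_j^{\alpha_j}=1$ on $\Lambda$, and put $\operatorname{supp}g=\{j:g_j\ne1\}$. By duality, $\mu_S$ is the number of $g\in\Gamma$ supported in $S$. Also, $\varepsilon_SD^S=0$ when $S$ is not admissible. Writing $R=\operatorname{supp}g\cup\operatorname{supp}g'$, we get

$$\Sigma=\sum_{g,g'\in\Gamma}\ \prod_i\ \sum_{R_i\subset S_i\subset\hat B_i}\varepsilon(|S_i|)D^{S_i},$$

with only finitely many nonzero terms.

Every $g\in\Gamma$ satisfies $\prod_{j\in\hat B_i}g_j=1$, so $|R_i|\ne1$. We may therefore replace $\varepsilon(|S_i|)$ by $(-1)^{|S_i|}$. This is immediate if $|R_i|\ge2$. If $R_i=\emptyset$, the replacement changes the inner sum by $1-\sum_{j\in\hat B_i}D_j=0$. Hence

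$$\Sigma=\sum_{g,g'\in\Gamma}\ \prod_{j\in R}(-D_j)\prod_{j\in\hat B\setminus R}(1-D_j).$$

We claim that every term with $R\ne\emptyset$ vanishes. Such a term is divisible by

$$\prod_{j\in R'}D_j\prod_{i:\,0_i\notin R}L_i .\tag{7}$$

We may assume that $V_R=\bigcap_{j\in R'}D_j$ is nonempty. One of $g,g'$ gives a nontrivial relation $\prod_{j\in R'}g_j^{\langle y,b_j\rangle}=1$ for all $y$. So the $b_j$ with $j\in R'$ are not part of a lattice basis. Thus $V_R$ lies in the singular locus of $P$ and misses $X$.

The tuples $(g_j)_{j\le N}$ and $(g'_j)_{j\le N}$ act on the Cox coordinates and fix pointwise the coordinate subspace over $V_R$. They multiply the $i$-th equation of $X$ by $g_{0_i}^{-1}$ and $(g'_{0_i})^{-1}$, respectively. So this equation vanishes on $V_R$ whenever $0_i\in R$. The equations with $0_i\notin R$ therefore have no common zero on $V_R$. Hence (7) is zero, which proves the claim.

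The remaining term gives $\Sigma=\prod_iL_i\prod_{j=1}^N(1-D_j)$. Since $c(\Omega_X^1)$ is the restriction of $\prod_{j=1}^N(1-D_j)/\prod_i(1-L_i)$, equation (6) is the asserted formula.

Finally, $Z$ has a pole at $0$ because $\int_XH^n>0$. So some divisor has $\nu=0$, and $\omega$ is normalized. ∎

## 4. The mirror pencil

We return to the weighted projective setting of §1.2. Write $H=\sum h_jD_j$ with $\sum h_jw_j=1$. The substitution $x_j=z^{h_j}u^{b_j}$ is an isomorphism of tori, and it identifies (4), for $t=z$, with $Y_z^\circ$.

Let $M=\prod_i\mathbb P^{|B_i|-1}$, with homogeneous coordinates $(\xi_j)_{j\in B_i}$ on the $i$-th factor. It has dimension $n+1$. Put

$$\sigma_i=\sum_{j\in B_i}\xi_j,\qquad\partial M=\Big\{\prod_j\xi_j\prod_i\sigma_i=0\Big\},\qquad W=\frac{\prod_j\xi_j^{w_j}}{\prod_i\sigma_i^{d_i}}.$$

The divisor $\partial M$ is snc. The substitution $x_j=\xi_j/\sigma_i$ identifies $Y_z^\circ$ with $\{W=z\}\subset M\setminus\partial M$. Up to sign, $\Omega=\frac{dz}z\wedge\omega$ becomes the standard invariant volume form of the torus $\{\prod\xi_j\ne0\}$. We resolve this pencil by blowing up strata, much as in [Pr].

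**Lemma 4.** *There is a sequence $\bar M\to M$ of blow-ups of codimension two boundary strata such that $W$ extends to a morphism $f:\bar M\to\mathbb P^1$. Write $\bar Y_z=f^{-1}(z)$.*

1. *Over $\mathbb C^*$, all boundary strata are smooth over the base and $f$ has exactly one critical point. This point is nondegenerate and has value $1/A$.*
2. *The fibres of $f$ are connected.*
3. *The only poles of $\Omega$ are simple poles along the strict transforms of the divisors $\{\xi_j=0\}$.*
4. *Every closed boundary stratum has $h^{p,q}=0$ for $p\ne q$.*
5. *If all $w_j=1$, then $\bar Y_0$ is a reduced snc divisor and $\operatorname{div}\Omega=-\bar Y_0$.*

*Proof.* For a boundary component $E$, put $o(E)=\operatorname{ord}_EW$ and $\nu(E)=1+\operatorname{ord}_E\Omega$. Initially $(o,\nu)$ is $(w_j,0)$ or $(-d_i,1)$. When $E\cap E'$ is blown up, the pair $(o,\nu)$ of the exceptional divisor is the sum of those of $E$ and $E'$.

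Call a nonempty intersection $E\cap E'$ *bad* if $o(E)>0>o(E')$, and call $o(E)-o(E')$ its size. Blow up a bad intersection of maximal size. The new divisor has order strictly between $o(E')$ and $o(E)$, and it meets only components that met $E\cap E'$. So all new bad intersections have smaller size. The process therefore terminates, and then $W$ is a morphism.

Every exceptional divisor has $\nu\ge1$, which gives part 3. If all $w_j=1$, induction shows that $(o,\nu)$ is always $(1,0)$ or $(-m,1)$ with $m\ge0$. This gives part 5.

The logarithmic form $dW/W$ has nonzero residue along every component of $\partial M$, so it does not vanish on $\partial M$. Blowing up strata preserves the logarithmic cotangent bundle. Hence $df/f$ does not vanish, as a logarithmic form, on the boundary of $\bar M$. At a point where $f$ is a unit, this says that $f$ is a submersion on the stratum through that point.

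Off the boundary, the function $\sum w_j\log x_j$ subject to $\sum_{j\in B_i}x_j=1$ has the single critical point $x_j=w_j/d_i$. Its Hessian there is real and negative definite, and $W=1/A$. This proves part 1.

By part 1, the finite map in the Stein factorization of $f$ is unramified over $\mathbb C^*$. If it has degree $m$, then $W$ is an $m$-th power. Since $\gcd(w_j)=1$, we get $m=1$, which is part 2.

Each open stratum of $\bar M$ is a Zariski locally trivial torus bundle over a product of hyperplane arrangement complements. So the class of each closed stratum is a polynomial in $\mathbb L$. These strata are smooth and projective, which gives part 4. ∎

**Lemma 5.** *For small $z\neq0$, the function $(2\pi i)^n\phi_0(z)$ is a period of $\omega$ on $\bar Y_z$.*

*Proof.* No $\sigma_i$ vanishes at a torus-fixed point of $M$, so $\bar M\to M$ is an isomorphism over a small closed polydisc around such a point. The distinguished boundary $\mathbb T$ of this polydisc is null-homologous in $\bar M$. It misses $\bar Y_z$ when $|z|<\min_{\mathbb T}|W|$. By the Gysin sequence, $\mathbb T$ is homologous in $\bar M\setminus\bar Y_z$ to the tube over some $\gamma\in H_n(\bar Y_z)$.

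By Lemma 4(3), the form $W\Omega/(W-z)$ has poles only along $\bar Y_z$, with residue $\omega$. With suitable orientations,

$$2\pi i\int_\gamma\omega=\sum_{k\ge0}z^k\int_{\mathbb T}W^{-k}\Omega=(2\pi i)^{n+1}\sum_{k\ge0}\frac{\prod_i(d_ik)!}{\prod_j(w_jk)!}z^k .\qquad∎$$

## 5. The variation of Hodge structure

For every $m\ge2$,

$$\#\{j:m\mid w_j\}\le\#\{i:m\mid d_i\}.$$

Indeed, the coordinates with $m\mid w_j$ span a weighted projective subspace of the singular locus. The equations with $m\nmid d_i$ vanish on it, so the other equations have no common zero there.

Consequently, after cancellation, the ratio of the $(k+1)$-st term of (1) to the $k$-th is

$$Az\,\frac{\prod_{p=0}^n(k+\epsilon+a_p)}{(k+\epsilon+1)^{n+1}},$$

where the $a_p$ are rational numbers in $(0,1)$. Their multiset is invariant under $a\mapsto1-a$, so $\sum a_p=(n+1)/2$. Thus $\phi_0,\dots,\phi_n$ form a basis of solutions of

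$$\mathcal L=\theta^{n+1}-Az\prod_{p=0}^n(\theta+a_p).$$

No $a_p$ is an integer, so the monodromy representation of $\mathcal L$ is irreducible [BH, Proposition 3.3]. Its local monodromy at $0$ is a single unipotent Jordan block.

Fix a Calabi–Yau model $(Y_z)_{z\in U}$. We shrink $U$ whenever convenient.

**Proposition 6.** *The variation $\bigoplus_kH^k(Y_z)$ is the orthogonal sum of a variation with finite monodromy and a primitive variation $\mathbb V\subset H^n$. The map $\gamma\mapsto\int_\gamma\omega$ identifies $\mathbb V^\vee$ with the local system of solutions of $\mathcal L$.*

*Each $\mathbb V^{n-p,p}$ is a line bundle, with frame $\eta_p=[\nabla_\theta^p\omega]$. The local monodromy $T$ of $\mathbb V$ at $1/A$ satisfies $\operatorname{rank}(T-1)=1$.*

*Proof.* The cohomology local systems of smooth projective families are semisimple [De]. An irreducible constituent that extends to $\mathbb C^*$ has rank one, and it has finite monodromy by the monodromy theorem.

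By Lemma 4(1), this applies to all constituents of the cohomology of the closed boundary strata $E_J\subset\bar Y_z$. By the Picard–Lefschetz formula, it also applies to all constituents of $\bigoplus_kH^k(\bar Y_z)$ with at most one exception, counted with multiplicity. The exception lies in $H^n$ and has $\operatorname{rank}(T-1)=1$.

Apply (F3) over $\mathbb C(z)$ to the form $\omega$. In terms of closed strata, it gives

$$[Y]=[\bar Y]+\sum_{J\ne\emptyset}c_J(\mathbb L)\,[E_J]$$

for certain series $c_J$. Let $\mathbb U$ be an irreducible local system. For smooth projective $V$ over $\mathbb C(z)$, consider the polynomial $\sum_k(-q)^k\operatorname{mult}(\mathbb U,H^k(V))$. By the theory of weights, this invariant extends additively and continuously to the completed Grothendieck ring, with $\mathbb L$ acting as $q^2$.

If $\mathbb U$ has infinite monodromy, the strata $E_J$ contribute nothing. So $\mathbb U$ has the same multiplicity in $H^k(Y_z)$ as in $H^k(\bar Y_z)$.

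By the theorem of the fixed part [De], the sum of the constituents with finite monodromy is a subvariation. Its orthogonal complement $\mathbb V$ is therefore zero or irreducible, and lies in $H^n$. It is primitive because $H^{n+2}$ has finite monodromy.

A common resolution of $Y$ and $\bar Y$ shows that $\omega$ has the same periods on both, with complex coefficients. By Lemma 5 and the irreducibility of $\mathcal L$, these periods include all solutions of $\mathcal L$. In particular, they have infinite monodromy. Since $h^{n,0}(Y_z)=1$, the form $\omega$ lies in one of the two summands, and this summand must be $\mathbb V$. As $\mathbb V^\vee$ is irreducible, the period map identifies it with the solutions of $\mathcal L$.

So $\mathbb V$ has rank $n+1$ and maximally unipotent monodromy at $0$. The logarithm of this monodromy has type $(-1,-1)$ on the limit mixed Hodge structure, which forces all Hodge numbers to be $1$. The Wronskian of $\mathcal L$ does not vanish on $U$, so $\omega,\dots,\nabla_\theta^n\omega$ is a frame of $\mathbb V$. Griffiths transversality now shows that $\eta_p$ is a frame of $\mathbb V^{n-p,p}$. ∎

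### Distinguished sections

Let $\gamma_q$ be the flat section of $\mathbb V^\vee$ with $\int_{\gamma_q}\omega=\phi_q$. This basis is adapted to the monodromy weight filtration at $0$. As in [EFM2, EP], the distinguished section $\tilde\eta_p$ is the class in $\mathbb V^{n-p,p}$ of the unique section $\tilde\omega_p$ of $\mathcal F^{n-p}\mathbb V$ such that $\int_{\gamma_q}\tilde\omega_p=\delta_{pq}$ for $q\le p$.

Explicitly, $\tilde\omega_0=\omega/I_0$ and $\tilde\omega_p=(\nabla_\theta\tilde\omega_{p-1})/I_p$, because these sections have periods $I_{p,q}/I_p$. Hence

$$\tilde\eta_p=\eta_p/J_p,\qquad J_p=I_0I_1\cdots I_p .\tag{8}$$

**Lemma 7.** *For $0\le p\le n$, we have $J_pJ_{n-p}=(1-Az)^{-1}$. Consequently,*

$$\sum_{p=0}^n(n-p)\log J_p=\sum_{0\le p\le n/2}\frac{(n+1-2p)^2}4\log I_p-\frac{n^2-1}8\log(1-Az).\tag{9}$$

*Proof.* Let $\langle\,,\rangle$ be the intersection form and put $\mathsf Y=\langle\omega,\nabla_\theta^n\omega\rangle$. Transversality gives $\langle\nabla_\theta^p\omega,\nabla_\theta^{n-p}\omega\rangle=(-1)^p\mathsf Y$. Differentiating these identities and taking their alternating sum gives

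$$2\langle\omega,\nabla_\theta^{n+1}\omega\rangle=(n+1)\,\theta\mathsf Y .$$

Since $\mathcal L\omega=0$ and $\sum a_p=(n+1)/2$, we obtain $(1-Az)\theta\mathsf Y=Az\mathsf Y$. So $\mathsf Y$ is a constant multiple of $(1-Az)^{-1}$.

The section $\tilde\omega_p$ lies in step $2n-2p$ of the weight filtration, and its image in the graded quotient is flat and nonzero. Hence

$$\langle\tilde\omega_p,\tilde\omega_{n-p}\rangle=(-1)^p\,\mathsf Y/(J_pJ_{n-p})$$

is a nonzero constant. Evaluating at $z=0$ proves the first claim.

For (9), use the first claim to eliminate the $J_p$ with $p>n/2$. Then collect the coefficient of $\log I_k$, using

$$\sum_{k\le p\le n/2}(n-2p)=\begin{cases}(n+1-2k)^2/4,&n\text{ odd},\\ \big((n+1-2k)^2-1\big)/4,&n\text{ even}.\end{cases}$$

For even $n$, also use $\log J_{n/2}=-\frac12\log(1-Az)$. ∎

## 6. Computation of the BCOV invariant

Put $\Theta_p=\omega\wedge\nabla_\theta\omega\wedge\dots\wedge\nabla_\theta^p\omega$, a section of $\bigwedge^{p+1}\mathbb V$. Its Hodge norm is $\prod_{k\le p}\|\eta_k\|$.

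**Lemma 8.** *Let $t$ be a local coordinate at a point $z_0\in\mathbb P^1\setminus U$, and let $0\le p\le n-1$. Put $\rho=(n-1)/2$. Then*

$$\log\|\Theta_p\|=\begin{cases}\min(0,\rho-p)\log|t|+o(\log|t|),&z_0=1/A,\\O(\log|t|),&z_0=\infty,\\o(\log|t|),&\text{otherwise}.\end{cases}$$

*Proof.* By Schmid's estimates [Sc, Theorem 6.6], flat sections of $\bigwedge^{p+1}\mathbb V$ and of its dual have norms bounded on sectors by a power of $|\log|t||$. In a flat frame, the coordinates of $\Theta_p$ are the Wronskians, with respect to $\theta$, of the $(p+1)$-element subsets of a basis of solutions. So $\log\|\Theta_p\|$ equals the maximum of $\log|\mathrm{Wr}|$ over these subsets, up to $O(\log|\log|t||)$.

This settles the nonsingular points of $\mathcal L$. It also settles $\infty$, which is a regular singular point with real exponents.

At $0$, we have $\phi_q=(\log z)^q/q!+O(z\log^qz)$. So all the Wronskians are bounded by powers of $|\log z|$, and $\mathrm{Wr}(\phi_0,\dots,\phi_p)\to1$.

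At $1/A$, take $t=\log(Az)$, so that $\theta=d/dt$. The indicial polynomial is

$$x(x-1)\cdots(x-n+1)(x-\rho).$$

The $T$-invariant solutions form a space of dimension $n$. They are meromorphic, and their orders are roots of the indicial polynomial. So this space has a basis $\psi_k=t^k+O(t^{k+1})$, for $0\le k<n$.

If $n$ is even, then $\rho\notin\mathbb Z$, and there is a further solution $\psi=t^\rho(1+O(t))$.

If $n$ is odd, then $T$ is unipotent. A further solution has the form $\psi=v\log t+h$, where $v\ne0$ is an invariant solution and $h$ is holomorphic. Subtracting a combination of the $\psi_k$, we may assume $h=O(t^n)$. The leading term of $\psi$ is then a multiple of $t^{\operatorname{ord}v}\log t$. So $\operatorname{ord}v$ is a double root of the indicial polynomial, and hence equals $\rho$.

In both cases, the Wronskians not involving $\psi$ are bounded, and $\mathrm{Wr}(\psi_0,\dots,\psi_p)$ is nonzero at $t=0$. If $p\le\rho$, those involving $\psi$ are $O(|\log t|)$. If $p>\rho$, they are $O(|t|^{\rho-p})$, and $\mathrm{Wr}(\psi_0,\dots,\psi_{p-1},\psi)$ is asymptotic to a nonzero multiple of $t^{\rho-p}$. ∎

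**Proposition 9.** *Put*

$$\kappa_0=\frac{(-1)^{n+1}}{12}\int_Xc_{n-1}(X)H,\qquad b=(-1)^{n+1}\frac{(n+1)(3n-2)}{24}.$$

*There is a constant $C>0$ such that, on $U$,*

$$\tau(Y_z)=C\,|z|^{2\kappa_0}|1-Az|^{2b}\,\|\eta_0\|^{\chi(Y_z)/6}\prod_{p=0}^n\|\eta_p\|^{2(-1)^{n+1}(n-p)} .\tag{10}$$

*Proof.* The summand with finite monodromy becomes a constant polarized variation on a finite cover. So the determinants of its Hodge bundles have local holomorphic frames of constant norm. Also, $\sum_p(n-p)\log\|\eta_p\|=\sum_{p<n}\log\|\Theta_p\|$. By (F1), the function

$$G=\log\tau-\frac{\chi(Y_z)}{12}\log\|\Theta_0\|^2+(-1)^n\sum_{p=0}^{n-1}\log\|\Theta_p\|^2$$

is harmonic on $U$. We find its growth at each puncture using Lemma 8.

- At $0$, Theorem C gives $G=\kappa_0\log|z|^2+o(\log|z|)$.
- At a puncture in $\mathbb C^*\setminus\{1/A\}$, Corollary 2 applies to $\bar M$ and gives $G=o(\log|t|)$.
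- At $\infty$, (F2) gives $G=O(\log|z|)$.
- At $1/A$, Corollary 2 again applies to $\bar M$. The sum $\sum_{p<n}\min(0,\rho-p)$ equals $-(n^2-1)/8$ for odd $n$ and $-n^2/8$ for even $n$.

So the coefficient of $\log|t|^2$ in $G$ at $1/A$ is

$$\frac{n+1}{24}+\frac{n^2-1}8=b\quad(n\text{ odd}),\qquad-\frac{n-2}{24}-\frac{n^2}8=b\quad(n\text{ even}).$$

Thus $G-\kappa_0\log|z|^2-b\log|1-Az|^2$ has removable singularities at all finite punctures. The resulting harmonic function on $\mathbb C$ is $O(\log|z|)$ at infinity, so it is constant. ∎

Now substitute (8) into (10), and use the equality $\chi(Y_z)=(-1)^n\chi(X)$ from Theorem C. This gives (2) with

$$F=-\frac{\int_Xc_{n-1}H}{24}\log z-\frac{(n+1)(3n-2)}{48}\log(1-Az)+\frac{\chi(X)}{24}\log I_0-\frac12\sum_{p=0}^n(n-p)\log J_p .$$

By (9), this is the series $F_1^B$ of (3). So Theorem B is proved, apart from the existence of the threefold models.

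**Example.** For $X_{3,3}$ we have $\int c_2H=54$, so $\kappa_0=9/2$ and $b=7/6$. The family in [EP] is fibrewise birational to ours under $z=(3\psi)^{-6}$, and $\tau$ is a birational invariant [FZ]. Up to a constant,

$$|z|^9|1-3^6z|^{7/3}=|\psi^{-68}(\psi^6-1)^{7/3}| .$$

This is the factor found in [EP].

## 7. Models and Gromov–Witten invariants

### 7.1. Proof of Theorem A

Let all $w_j=1$. By Lemma 4, the fibres $\bar Y_z$ for $z\notin\{0,1/A,\infty\}$ are smooth and connected, and $\omega$ trivializes their canonical bundles. So they form a Calabi–Yau model.

This model is semistable at $0$, so its local monodromies there are unipotent. By Lemma 4(4) and the weight spectral sequence [St], all its limit mixed Hodge structures at $0$ are Hodge–Tate.

By the Picard–Lefschetz formula, the complement of $\mathbb V$ has trivial monodromy at $1/A$. Its monodromy at $0$ is both finite and unipotent, hence trivial. So this complement is constant. It equals its own limit, and therefore has only types $(p,p)$. In particular $h^{n-1,1}=1$, since $n\ge3$. The distinguished sections of the constant part are flat and have constant norm, so they only affect $C$.

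It remains to identify $F_1^B$ with $F_1^A$. In our notation, Popa's theorem [Po, Theorem 1] states that

$$\sum_{d>0}N_1^d(X)Q^d=\frac{\chi(X)}{24}\log I_0+\frac{\int_Xc_{n-1}H}{24}\log\frac Qz-\mathcal R,$$

where

$$\mathcal R=\begin{cases}\displaystyle\frac{n+1}{48}\log(1-Az)+\sum_{p=0}^{(n-1)/2}\frac{(n+1-2p)^2}8\log I_p,&n\text{ odd},\\[3mm]\displaystyle\frac{n-2}{48}\log(1-Az)+\sum_{p=0}^{(n-2)/2}\frac{(n+1-2p)^2-1}8\log I_p,&n\text{ even}.\end{cases}$$

For odd $n$, this says exactly that $F_1^A(Q(z))=F_1^B(z)$. For even $n$, the same conclusion follows from the identity $\sum_{p\le n/2}\log I_p=-\frac12\log(1-Az)$ of Lemma 7. ∎

### 7.2. Models in dimension three

In the setting of Theorem C, suppose that $n=3$ and that the $L_i$ are nef and Cartier. Then the polytopes $\operatorname{conv}(0,b_j:j\in B_i)$ form a nef partition. Consider a nondegenerate complete intersection with these Newton polytopes. By [Ba1, BB], its closure in a maximal projective crepant partial resolution of the dual toric variety is smooth and has trivial canonical bundle.

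Nondegeneracy holds for general coefficients of the given monomials [Kh]. It also holds for (4) with general $t$, by Step 2 of §3. Hence Theorem C applies to Batyrev–Borisov mirror pairs of threefolds, with $P$ a maximal projective crepant partial resolution of the original ambient space.

We now construct the thirteen models. Their fibres are connected by Lemma 4(2). Theorem A covers the five threefolds in ordinary projective space. For the following five, every weight divides every degree, so the construction above applies directly. The semicolons separate the blocks.

$$X_6\subset\mathbb P(1,1,1,1,2),\qquad X_8\subset\mathbb P(1,1,1,1,4),\qquad X_{10}\subset\mathbb P(1,1,1,2,5),$$

$$X_{4,4}\subset\mathbb P(2,1,1;2,1,1),\qquad X_{6,6}\subset\mathbb P(3,2,1;3,2,1).$$

The remaining three are

$$X_{3,4}\subset\mathbb P(2,1,1;1,1,1),\qquad X_{2,6}\subset\mathbb P(3,1,1,1;1,1),\qquad X_{4,6}\subset\mathbb P(3,2,1;2,1,1).$$

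Number the blocks as displayed. In each case $d_1=2w_1$, every weight divides $d_1$, and $w_j\mid d_2$ for all $j\ne1$.

Subdivide the fan by the ray $-b_1$, and add this ray to the first block. Let $\xi_E$ be the new Cox coordinate. The new $L_1$ has the sections $\xi_1^2$ and $\xi_E^2\xi_j^{d_1/w_j}$ for $j\ne1$. The new $L_2$ has the sections $\xi_j^{d_2/w_j}$ for $j\ne1$. Neither collection has a common zero, so both divisors are nef and Cartier.

Hence, for a fixed general $c$, the following family in $z$ has a smooth projective model with trivial canonical bundle:

$$\frac c{x_1}+\sum_{j\in B_1}x_j=1,\qquad\sum_{j\in B_2}x_j=1,\qquad\prod_jx_j^{w_j}=z .$$

Choose $r$ with $r^2=1-4c$, and substitute

$$x_1-\tfrac12=r\big(x_1'-\tfrac12\big),\qquad x_1x_j=r^2x_1'x_j'\quad(j\in B_1\setminus\{1\}),\qquad x_j=x_j'\quad(j\in B_2).$$

Then $x_1^2-x_1+c=r^2(x_1'^2-x_1')$, so the first equation becomes $\sum_{j\in B_1}x_j'=1$. Since $\sum_{j\in B_1\setminus\{1\}}w_j=w_1$, the last equation becomes $\prod_j(x_j')^{w_j}=z/r^{2w_1}$.

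After rescaling $z$, this family is therefore birational to $(Y_z^\circ)$. This completes the proof of Theorem B. ∎
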